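\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bK}{\mathbf K}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\gE}{\gamma_{\mathrm E}}

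\title{Feynman periods of random 4-regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P(G)$ denote the Feynman period of a primitive 4-regular graph $G$, an integral of the inverse square of a spanning tree polynomial. We find an asymptotic formula for the average of $P(G)$ over all such graphs with $n$ vertices. This determines the large-order behaviour of the primitive part of the beta function of $\phi^4$ theory in four dimensions. The formula confirms the growth $L!\,L^{9/2}$ conjectured from instanton calculations, and shows that the conjectured leading constant is too small by a factor of $\sqrt e$. We also obtain the asymptotic distribution of the period of a random primitive graph. It is governed by the short cycles, and is not the log-gamma law suggested by numerical experiments.
\end{abstract}

\section{Introduction}\label{s:intro}

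A simple 4-regular graph $G$ with $n\ge5$ vertices is \emph{primitive} if at least six edges leave every set of $s$ vertices, for $2\le s\le n-2$. Deleting one vertex of $G$ leaves a graph with $2L$ edges, where $L=n-2$ is called the \emph{loop order}. Give these edges variables $z_1,\dots,z_{2L}$, and let $\Psi=\sum_T\prod_{e\notin T}z_e$, summed over the spanning trees $T$ of the smaller graph. The \emph{period} of $G$ is
\[
P(G)=\int_{(0,\infty)^{2L-1}}\frac{dz_1\cdots dz_{2L-1}}{\Psi(z_1,\dots,z_{2L-1},1)^2}.
\]
This integral converges and does not depend on the choices made. See Schnetz~\cite{Schnetz} for these facts and for further background.

Periods are the contributions to the beta function of four-dimensional $\phi^4$ theory from diagrams without subdivergences. Their total at loop order $L$ is
\begin{equation}\label{eq:beta}
\beta_L=48\,(L+2)\sum_G\frac{P(G)}{|\Aut G|},
\end{equation}
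where $G$ runs over the isomorphism classes of primitive graphs with $L+2$ vertices. Lipatov~\cite{Lipatov} introduced a heuristic saddle point method, the instanton method, for predicting the growth of perturbation series. McKane, Wallace and de Alcantara Bonfim~\cite{MWB} applied it to the minimally subtracted beta function. A long-standing conjecture holds that the primitive graphs alone account for the resulting asymptotics; see Kompaniets and Panzer~\cite{KP} and Balduf~\cite{Balduf}. Explicitly, the conjecture is that
\begin{equation}\label{eq:conj}
\beta_L\ \overset{?}{\sim}\ \frac{144\,e^{-15/4-3\gE}}{\pi^{3/2}A^6}\;L!\,L^{9/2},
\end{equation}
where $\gE$ is Euler's constant and $A=1.2824\ldots$ is the Glaisher--Kinkelin constant.

The rigorous results are much less precise. Work of de Calan and Rivasseau~\cite{dCR} gives bounds of the form $C^LL!$. Magnen, Nicol\`o, Rivasseau and S\'en\'eor~\cite{MNRS} proved an upper bound with Lipatov's exponential rate for a related sum of amplitudes in the massive theory. To our knowledge, neither the exponent $9/2$ nor the existence of a leading constant had been proved, and the computations in~\cite{Balduf} were inconclusive.

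Let $\cG_n$ be a uniformly random primitive graph on $\{1,\dots,n\}$. Almost all 4-regular graphs are primitive, so this is essentially the random 4-regular graph. Our main result shows that \eqref{eq:conj} has the correct order, and becomes true when its right side is multiplied by $\sqrt e$.

\begin{theorem}\label{thm:mean}
As $n\to\infty$,
\[
\E P(\cG_n)\sim 3\sqrt{\frac2\pi}\;\frac{e^{1/2-3\gE}}{A^6}\;n^{5/2}\Big(\frac32\Big)^n .
\]
Equivalently, as $L\to\infty$,
\[
\beta_L\sim\frac{144\,e^{-13/4-3\gE}}{\pi^{3/2}A^6}\;L!\,L^{9/2}.
\]
\end{theorem}

The last constant is approximately $0.0399$, against $0.0242$ in \eqref{eq:conj}. We make no claim about the full beta function, to which other graphs also contribute.

The same calculation determines how the periods are distributed around their mean. For $l\ge0$ and $j\ge3$, define
\begin{equation}\label{eq:zeta}
d_l=\frac{(l+1)(l+2)(2l+3)}6,\qquad
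\zeta_j=\sum_{l\ge1}d_l\Big(\frac2{(l+1)(l+2)}\Big)^j ,
\end{equation}
and let $\lambda_j=3^j/(2j)$ for all $j\ge1$.

\begin{theorem}\label{thm:distribution}
Let $Z_3,Z_4,\dots$ be independent Poisson random variables with $\E Z_j=\lambda_j$. Then
\[
\frac{P(\cG_n)}{\E P(\cG_n)}\ \overset{d}{\longrightarrow}\ W=\prod_{j\ge3}(1+\zeta_j)^{Z_j}e^{-\lambda_j\zeta_j},
\]
with convergence of all positive moments.
\end{theorem}

Thus, asymptotically, each $j$-cycle multiplies the period by the factor shown in Table~\ref{tab:zeta}. A strong correlation between periods and cycle counts was observed numerically by Balduf and Shaban~\cite{BS}.

\begin{table}[ht]
\centering
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$j$&$3$&$4$&$5$&$6$&$7$\\ \hline
$1+\zeta_j$&$4/3$&$1.0776$&$1.0228$&$1.0072$&$1.0023$\\ \hline
\end{tabular}
\caption{The effect of a $j$-cycle, rounded to four decimal places for $j\ge4$.}\label{tab:zeta}
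\end{table}

On the basis of simulations, Borinsky and Favorito~\cite{BF} proposed that the limit law is log-gamma, meaning that $\log W$ is a shifted gamma variable.

\begin{corollary}\label{cor:gamma}
The limit law of the normalised period is neither log-gamma nor log-normal.
\end{corollary}

Our approach comes from the work of Greenhill, Isaev and Liang~\cite{GIL} on the number of spanning trees in random regular hypergraphs, which builds on Greenhill, Kwan and Wind~\cite{GKW}. They apply the small subgraph conditioning method of Robinson and Wormald~\cite{RW}. To calculate the moments, they condition on a forest, treat its components as the cells of an irregular configuration model, and cut each short cycle into paths of the forest. We do the same, with a forest that carries the singularities of the period integral.

Several other ideas are borrowed. The passage to the sphere and the special treatment of the conformal modes go back to Lipatov~\cite{Lipatov}. Our power counting bound follows Feldman, Magnen, Rivasseau and S\'en\'eor~\cite{FMRS}. The use of multiplicative operator norms to control higher moments is due to Galanis, \v Stefankovi\v c and Vigoda~\cite{GSV}. The argument in Section~\ref{s:conc-proof} is modelled on the concentration--compactness principle of Lions~\cite{Lions}.

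\section{Preliminaries}\label{s:prelim}

We assume throughout that $n$ is large. The letters $c$ and $C$ denote positive constants which may change from line to line, and ``a.a.s.''\ means with probability tending to one. We write $a\wedge b=\min\{a,b\}$. Distances between probability measures on a compact metric space are Wasserstein distances.

\subsection{Configuration model}\label{s:config}

Take $n$ \emph{cells}, each containing four \emph{points}. There are $(4n-1)!!$ \emph{pairings} of the points, and we identify each with a 4-regular multigraph on the cells. A simple graph arises from $24^n$ pairings. Unless stated otherwise, $\Pr$ and $\E$ refer to a uniformly random pairing $G$.

Let $X_j$ be the number of $j$-cycles. Bollob\'as~\cite{Bollobas} showed that $X_1,X_2,\dots$ converge jointly to independent Poisson variables with means $\lambda_j$. Wormald~\cite{Wormald} showed that, for fixed $d,g\ge3$, a random $d$-regular graph of girth at least $g$ a.a.s.\ has no cut with fewer than $(d-2)g$ edges and a cycle on each side. Taking $(d,g)=(4,3)$ gives
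\begin{equation}\label{eq:prim}
\Pr(G\text{ is primitive})\sim\Pr(G\text{ is simple})\sim e^{-15/4}.
\end{equation}
Call a simple cubic graph on $\ell$ vertices \emph{robust} if at least five edges leave every set of $s$ vertices, for $3\le s\le \ell/2$. The case $(d,g)=(3,5)$ shows that, for large even $\ell$, at least $c\,(3\ell-1)!!$ pairings of $\ell$ cells of size three are robust.

A \emph{subpairing} on a set of cells is a set of disjoint pairs of their points. The unpaired points are \emph{free}. A subpairing is \emph{sparse} if it has no loops and every set of $s\ge2$ cells spans at most $2s-3$ pairs. Any subpairing of a primitive pairing which meets at most $n-2$ cells is sparse.

For $0\le j\le s$, the number of ways to choose $s$ cells and $s+j$ disjoint pairs of their points is at most
\begin{equation}\label{eq:count}
\binom ns2^{4s}(4s)^{s+j}\le C^s\,(s/n)^j\,n^{s+j},
\end{equation}
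with $C$ absolute. A given set of $m\le n$ pairs lies in $G$ with probability at most $n^{-m}$.

\subsection{Small subgraph conditioning method}

We use the following form of Janson's theorem.

\begin{theorem}[{\cite[Theorem 1]{Janson}}]\label{thm:janson}
Let $\lambda_j>0$ and $\zeta_j>-1$ for $j\ge3$. For each $n$, let $Y,X_3,X_4,\dots$ be nonnegative random variables on one probability space, where $\E Y>0$ and the $X_j$ are integers. Suppose that
\begin{itemize}
\item[\emph{(A1)}] the $X_j$ converge jointly to independent Poisson variables $Z_j$ with means $\lambda_j$;
\item[\emph{(A2)}] $\E(Y\mid X_3=i_3,\dots,X_m=i_m)/\E Y\to\prod_{j=3}^m(1+\zeta_j)^{i_j}e^{-\lambda_j\zeta_j}$ for all fixed $i_3,\dots,i_m$;
\item[\emph{(A3)}] $\sum_j\lambda_j\zeta_j^2<\infty$;
\item[\emph{(A4)}] $\E Y^2/(\E Y)^2\to\exp\big(\sum_j\lambda_j\zeta_j^2\big)$.
\end{itemize}
Then $Y/\E Y$ converges in distribution to $\prod_{j\ge3}(1+\zeta_j)^{Z_j}e^{-\lambda_j\zeta_j}$.
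\end{theorem}

\subsection{The period as an integral over the sphere}

Let $\Sp$ be the unit sphere in $\R^5$, with uniform probability measure $\mu$. Integrals are taken with respect to powers of $\mu$ unless another measure is shown. Define
\[
K(x,y)=\frac4{3\,|x-y|^2}\ \ge\ \frac13 .
\]
This is the Green's function of the conformal Laplacian, normalised to have mean one. On the spherical harmonics of degree $l$, which form a space of dimension $d_l$, it has eigenvalue $2/((l+1)(l+2))$.

A \emph{configuration} $x$ assigns a position $x_v$ to each cell $v$, and the points of $v$ share this position. For a subpairing $F$ and a kernel $J$, we write
\[
\prod_FJ=\prod_{uv\in F}J(x_u,x_v),\qquad t(F,J)=\int\prod_FJ .
\]
The integral $t(G,K)$ is infinite, because of the action of the M\"obius group. We remove this symmetry with the weight
\[
w(x)=\exp\Big(-\frac{15}{8n}\Big|\sum_vx_v\Big|^2\Big)\;\one\Big\{\Big|\sum_vx_v\Big|\le n^{2/3}\Big\}.
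\]
The next two lemmas are proved in Sections~\ref{s:gauge-proof} and~\ref{s:power-proof}.

\begin{lemma}\label{lem:gauge}
There are functions $\rho=\rho_n:\Sp^n\to[0,C]$ such that every primitive $G$ satisfies
\[
P(G)=3\pi^2\Big(\frac{6n}{5\pi}\Big)^{5/2}\Big(\frac32\Big)^n\,Y(G),\qquad\text{where}\quad Y(G)=\int\rho\,w\prod_GK .
\]
Moreover, $\rho\to1$ along any sequence of configurations whose empirical measures tend to $\mu$.
\end{lemma}

The \emph{level} of a pair $e=uv$ is $\lev(e)=\lfloor\log_2(2/|x_u-x_v|)\rfloor\ge0$, so $K(x_u,x_v)\le4^{\lev(e)+1}$. A paired point has the level of its pair, and a free point has level zero. Let $\osc(v)$ be the difference between the largest and smallest levels of the four points of $v$, and put $\Osc=\sum_v\osc(v)$.

\begin{lemma}\label{lem:power}
There is an absolute constant $C$ with the following properties.
\begin{itemize}
\item[\emph{(a)}] If $F$ is a sparse subpairing on $s$ cells then $\int2^{\Osc/4}\prod_FK\le C^s$.
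\item[\emph{(b)}] If $G$ is a primitive pairing on $n$ cells then $\int2^{\Osc/4}\,w\prod_GK\le C^n$.
\end{itemize}
\end{lemma}

For primitive $G$, let $I(G)=\int w\prod_GK$. For all other pairings put $Y(G)=I(G)=0$. Thus $Y\le CI$.

\section{Moments}\label{s:moments}

We treat all moments together. Fix an integer $k\ge1$, let $\Omega=\Sp^k$, and denote its uniform measure by $\mu$ also. Writing superscripts for the $k$ coordinates, put
\[
\bK(x,y)=\prod_{i=1}^kK(x^i,y^i),\qquad \bw(x)=\prod_{i=1}^kw(x^i).
\]
Then $I(G)^k=\int_{\Omega^n}\bw\prod_G\bK$ for primitive $G$.

Let $T$ be the integral operator with kernel $\bK$. Products of spherical harmonics give an orthonormal basis $f_0,f_1,\dots$ of eigenfunctions, with eigenvalues $\theta_\alpha>0$. We take $f_0=1$, and let $f_1,\dots,f_{5k}$ be the coordinate functions multiplied by $\sqrt5$. Then
\[
\theta_0=1,\qquad\theta_1=\dots=\theta_{5k}=\tfrac13,\qquad\theta_\alpha\le\tfrac16\quad(\alpha>5k).
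\]

The \emph{edge measure} $\omega(G,x)$ is the joint law of the positions of a uniformly random point and its partner. Let $\omega_*$ be the probability measure on $\Omega^2$ with density $\bK$. The following lemma locates the main contribution to $\E I^k$. Its proof is given in Section~\ref{s:conc-proof}.

\begin{lemma}\label{lem:conc}
Fix $\delta,\tau>0$ and $M\ge1$.
\begin{itemize}
\item[\emph{(a)}] $\E I^k\le e^{o(n)}$.
\item[\emph{(b)}] The pairs $(G,x)$ with $\dist(\omega(G,x),\omega_*)\ge\delta$ contribute $o(1)$ to $\E I^k$.
\item[\emph{(c)}] The pairings which have a cut with at most four edges and at least $\tau n$ cells on each side contribute at most $e^{-\tau n+o(n)}$ to $\E\,t(G,K\wedge M)^k$.
\end{itemize}
\end{lemma}

\subsection{Splitting the kernel}

On $\Sp^2$ we have $K=\frac13\sum_{j\ge0}u^j$, where $u=(1+x\cdot y)/2$. Each $u^j$ is a nonnegative, positive semidefinite, rotation-invariant kernel of finite rank. For a fixed integer $r$, define
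\[
\bK_0(x,y)=\prod_{i=1}^k\Big(\frac13\sum_{j<r}u(x^i,y^i)^j\Big),\qquad \bK_1=\bK-\bK_0\ge0 .
\]
The kernel $\bK_0$ is continuous and strictly positive. The corresponding operators $T_0,T_1$ have eigenvalues $a_\alpha,b_\alpha\ge0$ on $f_\alpha$, with $a_\alpha+b_\alpha=\theta_\alpha$. Choose $q\ge5k$ so that $a_\alpha=0$ for $\alpha>q$. Put $\eps=b_0$ and $\kappa=a_0=1-\eps$. Then $\bK_1/\eps$ is a symmetric Markov kernel, so $b_\alpha\le\eps$.

The ratio $\bK_1/\bK=1-\prod_i(1-u(x^i,y^i)^r)$ is continuous. For any $\eta>0$, all sufficiently large $r$ satisfy
\begin{equation}\label{eq:eta}
\eps\le\eta\qquad\text{and}\qquad \bK_1/\bK\le\eta\prod_{i=1}^k2^{\lev^i/4},
\end{equation}
where $\lev^i$ is the level in the $i$th coordinate. We fix $\eta$ sufficiently small in terms of $k$, and then fix $r$. In this section and the next, constants may depend on $k$ and $r$ unless we say otherwise.

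We will expand $\prod_G\bK=\sum_{H\subseteq G}\prod_H\bK_1\prod_{G\setminus H}\bK_0$. Let $\delta_n\to0$ sufficiently slowly. Define $\cN$ to be the set of pairs $(H,x)$ such that $|H|/(2n)$ is within $\delta_n$ of $\eps$, and the empirical measures of the positions of the paired points and of the free points of $H$ are both within $\delta_n$ of $\mu$. Define a finite measure $Q$ on triples $(G,H,x)$ by
\[
Q(\cE)=\E\sum_{\substack{H\subseteq G\\ H\text{ sparse}}}\int\one_\cE\,\one_\cN\,\bw\prod_H\bK_1\prod_{G\setminus H}\bK_0 .
\]
Here $G$ ranges over all pairings, primitive or not.

\begin{lemma}\label{lem:reduce}
For any event $\cE$ determined by $G$,
\[
\E(Y^k\one_\cE)=(1+o(1))\,Q(\cE\cap\{G\text{ is primitive}\})+o(1).
\]
\end{lemma}

\begin{proof}
Given $(G,x)$, the expansion places each pair in $H$ independently with probability $\bK_1/\bK$. Suppose first that $\cN$ is defined with a fixed tolerance in place of $\delta_n$. If $\omega(G,x)$ is close enough to $\omega_*$ then $(H,x)\in\cN$ with probability at least $1-e^{-cn}$. This follows from the continuity of $\bK_1/\bK$ and Hoeffding's inequality, applied to finitely many test functions.

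By Lemma~\ref{lem:conc}(a),(b), the complement of $\cN$ therefore contributes $o(1)$ to $\E I^k$, and hence to $\E Y^k$. This remains true if the tolerance tends to zero slowly. On $\cN$ we have $\rho(x^i)=1+o(1)$ for each $i$, and $H$ is sparse whenever $G$ is primitive.
\end{proof}

\subsection{Pairing the free points}

Fix $(H,x)$. We regard the components of $H$ as irregular cells, containing $N=4n-2|H|$ free points in total. Let $y_1,\dots,y_N$ be the positions of these points, and let $h$ be the average of $\prod(\bK_0/\kappa)$ over all pairings of them. For $1\le\alpha\le q$, put
\[
\xi_\alpha=N^{-1/2}\sum_{i=1}^Nf_\alpha(y_i),\qquad c_\alpha=\frac{a_\alpha}{\kappa+a_\alpha}.
\]

\begin{lemma}\label{lem:haf}
Uniformly on $\cN$, we have $h\le C\exp\big(\sum_{\alpha=1}^q(c_\alpha+o(1))\xi_\alpha^2/2\big)$. If also $\xi$ is bounded then
\[
h\sim\prod_{\alpha=1}^q(1-c_\alpha)^{1/2}\,e^{c_\alpha\xi_\alpha^2/2}.
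\]
Both statements remain true after deleting a bounded even number of free points.
\end{lemma}

\begin{proof}
Write $\bar a_\alpha=a_\alpha/\kappa\le2/5$, and $\varphi_z=\sum_{\alpha=1}^q\sqrt{\bar a_\alpha}\,z_\alpha f_\alpha$ for $z\in\R^q$. If $(g_0,g)$ is a standard Gaussian vector in $\R\times\R^q$ then $g_0+\varphi_g$ has covariance $\bK_0/\kappa$. Wick's formula gives $h=\E\prod_i(g_0+\varphi_g(y_i))/\E g_0^N$. Substituting $g=g_0z$ and integrating over $g_0$, we obtain
\[
h=\frac{\int_{\R^q}\prod_i(1+\varphi_z(y_i))\,(1+|z|^2)^{-(N+q+1)/2}\,dz}{\int_{\R^q}(1+|z|^2)^{-(N+q+1)/2}\,dz}.
\]
The denominator is asymptotic to $(2\pi/N)^{q/2}$.

Let $\vartheta_n\to0$ slowly. For $|z|>\vartheta_n$, the average of $(1+\varphi_z(y_i))^2$ is at most $1+\frac23|z|^2$. By the AM--GM inequality, this region contributes $O(e^{-cN\vartheta_n^2})$ to the numerator, which is negligible. For $|z|\le\vartheta_n$, the logarithm of the integrand is
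\[
\sqrt N\sum_\alpha\sqrt{\bar a_\alpha}\,\xi_\alpha z_\alpha-\frac N2\sum_\alpha(1+\bar a_\alpha+o(1))z_\alpha^2 .
\]
Gaussian integration gives both estimates. We used only that $N$ has order $n$ and that the empirical measure of the $y_i$ tends to $\mu$, so the last assertion follows.
\end{proof}

\subsection{The forest}

Let $H$ be obtained from a uniformly random pairing $G^\circ$ by keeping each pair independently with probability $\eps$. We call this the \emph{percolation law}. Define a finite measure $\nu$ on pairs $(H,x)$ by multiplying the product of this law and $\mu^n$ by
\[
\one\{H\text{ is sparse},\ |H|\le3\eps n\}\prod_H(\bK_1/\eps).
\]
A given $H$ has percolation probability $\eps^{|H|}\kappa^{N/2}(N-1)!!/(4n-1)!!$. Hence the marginal of $Q$ on $(H,x)$ is $\one_\cN\,\bw h\,d\nu$.

The \emph{cyclic part} of $H$ is the union of the components which are not trees. Let $s(H)$ be its number of cells, and let $X_j'$ be the number of $j$-cycles in $H$. Under $\nu$, given $H$, the positions in different components are independent. On each tree they form a stationary Markov chain with kernel $\bK_1/\eps$.

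Define $R=(S,D)\in\R^q\times\R^q$ by
\[
S_\alpha=n^{-1/2}\sum_vf_\alpha(x_v),\qquad D_\alpha=n^{-1/2}\sum_v\deg_H(v)f_\alpha(x_v).
\]
Then $\xi=\sqrt{n/N}\,(4S-D)$, and $\bw=\exp\big(-\frac38\sum_{\alpha=1}^{5k}S_\alpha^2\big)$ on the support of $\bw$.

\begin{lemma}\label{lem:forest}
Let $\bar\nu$ be $\nu$ normalised to a probability measure.
\begin{itemize}
\item[\emph{(a)}] The total mass of $\nu$ tends to $(1-3\eps)^{1/2}\exp\big(\sum_{j\ge3}\lambda_j\tr T_1^j\big)$. Under $\bar\nu$, the variable $s(H)$ is tight, and the $X_j'$ for $j\ge3$ converge jointly to independent Poisson variables with means $\lambda_j\tr T_1^j$.
\item[\emph{(b)}] Under $\bar\nu$, the event $\cN$ holds a.a.s. The pairs $(\xi_\alpha,S_\alpha)$ converge jointly to centred Gaussian vectors, independent of each other and of the limits in \emph{(a)}, with
\[
\Var\xi_\alpha=1+\frac{3\kappa}{1-3b_\alpha},\qquad\Cov(\xi_\alpha,S_\alpha)=\frac{2\sqrt\kappa}{1-3b_\alpha},\qquad \Var S_\alpha=\frac{1+b_\alpha}{1-3b_\alpha}.
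\]
\item[\emph{(c)}] $\nu(|R|\ge t)\le Ce^{-0.47t^2}$ for $0\le t\le c\sqrt n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $F$ be a possible cyclic part, with $s$ cells and $s+j$ pairs. Then $0\le j\le s\le3\eps n$. There are $2(s-j)$ free points in $F$, and at most three in each cell. We can therefore choose at least $(s-j)/3$ distinct pairs of $F$, each assigned to a different incident cell with a free point. In each coordinate, the level of such a pair is at most the oscillation of its cell. By \eqref{eq:eta} and Lemma~\ref{lem:power}(a), $t(F,\bK_1)\le C^{ks}\eta^{(s-j)/3}$. Now \eqref{eq:count} gives
\begin{equation}\label{eq:cyclic}
\sum_F\Pr(F\subseteq G^\circ)\,t(F,\bK_1)\,e^{s}\le\sum_{s\le3\eps n}\,\sum_{j=0}^sC_k^s\,\eta^{(s-j)/3}(s/n)^j,
\end{equation}
where $C_k$ depends only on $k$. Since $s/n\le3\eta$, each summand is at most $2^{-s}$ when $\eta$ is small.

It follows that $\nu(s(H)>B)=O(e^{-B})$, and by dominated convergence the terms with $j\ge1$ total $o(1)$. The same conclusions hold for the percolation law, up to the negligible event $|H|>3\eps n$, on replacing $t(F,\bK_1)$ by $\eps^{s+j}$.

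So we may suppose that the cyclic part has bounded size and unicyclic components. Such an $H$ is sparse exactly when it has no cycle of length one or two. In that case, integrating out the leaves gives
\[
t(H,\bK_1/\eps)=\prod_{j\ge3}\big(\eps^{-j}\tr T_1^j\big)^{X_j'}.
\]
(The formula $\tr T_1^j$ for the integral around a $j$-cycle follows by monotone convergence from the power series for $\bK_1$.) Under the percolation law, the $X_j'$ are asymptotically independent Poisson variables with means $\lambda_j\eps^j$. Since $\exp(-\sum_{j\ge1}\lambda_j\eps^j)=(1-3\eps)^{1/2}$, part (a) follows.

\smallskip
(b) On the event $s(H)\le B$, the law of $H$ under $\bar\nu$ has bounded density with respect to the percolation law. So $H$ converges locally in probability to subcritical percolation on the 4-regular tree. Its component sizes have exponential tails and are a.a.s.\ $O(\log n)$.

Condition on $H$ and on the positions in its cyclic part. The trees make independent contributions, so the law of large numbers gives $\cN$, and Lindeberg's theorem applies to $R$. For cells $u,v$ at distance $m$ in one tree, the mean of $f_\alpha(x_u)f_{\alpha'}(x_v)$ is $(b_\alpha/\eps)^m$ if $\alpha=\alpha'$, and zero otherwise.

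In the 4-regular tree there are $4\cdot3^{m-1}$ paths of length $m\ge1$ from a cell, each kept with probability $\eps^m$. The number of free points at a cell is $\operatorname{Bin}(4,\kappa)$. At the two ends of a kept path, the numbers are independent $\operatorname{Bin}(3,\kappa)$ variables. Since $N\sim4\kappa n$, the three limiting quantities are
\[
\frac{4\kappa+12\kappa^2+9\kappa^2\sigma}{4\kappa},\qquad\frac{4\kappa+3\kappa\sigma}{\sqrt{4\kappa}},\qquad1+\sigma,\qquad\text{where }\sigma=\frac{4b_\alpha}{1-3b_\alpha}.
\]
These simplify to the stated values, and do not depend on the conditioning.

\smallskip
(c) For $z,z'\in\R^q$, let $U_v=\sum_\alpha(z_\alpha+\deg_H(v)z'_\alpha)f_\alpha(x_v)$ and $\Delta=|z|^2+|z'|^2$. If $\Delta$ is below a small constant then $|U_v|\le1/100$. A centred variable $U$ satisfies $\E e^U\le1+\frac12e^{\|U\|_\infty}\Var U$.

Consider the conditional mean of $\exp(\sum_vU_v)$ given $H$. An isolated cell contributes a factor of at most $e^{0.51|z|^2}$. In any tree $\Var U_v\le17\Delta$, by orthonormality, so a tree with $s\ge2$ cells contributes at most $1+9s^2e^s\Delta$. The cyclic part contributes at most $e^{s(H)}$.

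Fix $G^\circ$ and the cyclic part $F$, and expand the product over the nontrivial trees. Its mean is bounded by a sum over families of disjoint subtrees of $G^\circ$ which avoid $F$, where a subtree with $s$ cells has weight $9s^2e^s\Delta\,\eps^{s-1}$. There are at most $C^sn$ subtrees with $s$ cells, so this sum is at most $e^{C'\eps\Delta n}$, with $C'$ absolute. Summing over $F$ by \eqref{eq:cyclic}, and taking $\eta$ small, we find that
\[
\int e^{v\cdot R}\,d\nu\le Ce^{0.52|v|^2}\qquad\text{for all }v\in\R^{2q}\text{ with }|v|\le c\sqrt n .
\]
Part (c) follows from Chernoff's bound, applied in a sufficiently fine finite set of directions.
\end{proof}

\begin{lemma}\label{lem:mass}
The density $\one_\cN\,\bw h$ is uniformly integrable with respect to $\nu$. The total mass of $Q$ tends to
\[
\exp\Big(\sum_{j\ge3}\lambda_j\tr T_1^j\Big)\prod_{\alpha=0}^q(1-3b_\alpha)^{1/2}\prod_{\alpha=5k+1}^q(1-3\theta_\alpha)^{-1/2}.
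\]
Under the normalised measure $\bar Q$, the $X_j'$ have the same joint limit as under $\bar\nu$.
\end{lemma}

\begin{proof}
On $\cN$ we have $|R|=o(\sqrt n)$ and $\xi_\alpha^2=(4/\kappa+o(1))(S_\alpha-D_\alpha/4)^2$. For small $\eta$, the number $2c_\alpha/\kappa$ is less than $0.51$ when $\alpha\le5k$, and less than $0.29$ otherwise. Also $(S_\alpha-D_\alpha/4)^2\le\frac54S_\alpha^2+\frac5{16}D_\alpha^2$. Lemma~\ref{lem:haf} and the formula for $\bw$ now give
\[
\bw h\le Ce^{0.4|R|^2}.
\]
Uniform integrability follows from Lemma~\ref{lem:forest}(c).

We may therefore pass to the Gaussian limit in Lemma~\ref{lem:forest}(b), which is independent of the cycle counts. Let $g=3/4$ if $\alpha\le5k$, and $g=0$ otherwise. The index $\alpha$ contributes the factor
\[
(1-c_\alpha)^{1/2}\,\E\,e^{(c_\alpha\xi_\alpha^2-gS_\alpha^2)/2}
=\Big(\frac{1-3\theta_\alpha}{1-3b_\alpha}\,(1+g\Var S_\alpha)+\frac{4ga_\alpha}{(1-3b_\alpha)^2}\Big)^{-1/2}.
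\]
For $\alpha>5k$ this equals $((1-3b_\alpha)/(1-3\theta_\alpha))^{1/2}$. For $\alpha\le5k$ we have $3a_\alpha=1-3b_\alpha$, and it equals $(1-3b_\alpha)^{1/2}$. Multiplying by the mass in Lemma~\ref{lem:forest}(a) completes the proof.
\end{proof}

In particular, any event determined by $(H,x)$ which has small probability under $\bar\nu$ also has small probability under $\bar Q$.

\section{Effect of short cycles}\label{s:cycles}

Under $\bar Q$, given $(H,x)$, the free points are paired with probability proportional to $\prod\bK_0$. We refer to these pairs as \emph{new}. Let $\cE_B$ be the event that $s(H)\le B$ and $|R|\le B$. By Lemmas~\ref{lem:forest} and~\ref{lem:mass}, its probability is arbitrarily close to one for large $B$ and $n$.

\begin{lemma}\label{lem:cycles}
Under $\bar Q$, the cycle counts $X_j$ of $G$ converge jointly to independent Poisson variables. The limiting means are $\lambda_j\sum_{\alpha=0}^q(\theta_\alpha^j-b_\alpha^j)$ for $j=1,2$, and $\lambda_j\tr T^j$ for $j\ge3$.
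\end{lemma}

\begin{proof}
Condition on $(H,x)\in\cE_B$. Deleting a bounded number of free points changes $\xi$ by $o(1)$, so by Lemma~\ref{lem:haf} it changes $h$ by a factor $1+o(1)$. Hence any bounded set $F$ of disjoint pairs of free points is present with probability
\begin{equation}\label{eq:local}
(1+o(1))\prod_F\frac{\bK_0}{4\kappa^2n}.
\end{equation}

A \emph{segment} of length $m\ge0$ is a directed path with $m$ edges in $H$, together with a free point at each end. For $m=0$ these two points must be distinct. As in Lemma~\ref{lem:forest}(b), the number of segments of length $m$ is $(12\kappa^2(3\eps)^m+o(1))n$ in probability. The empirical law of their two end positions tends to that of $m$ steps of the stationary chain with kernel $\bK_1/\eps$.

A directed cycle not contained in $H$ is a cyclic sequence of disjoint segments, joined by new pairs. Each segment of bounded length meets only $O(1)$ others. By \eqref{eq:local} and the continuity of $\bK_0$, a segment of length $m$ followed by a new pair contributes the operator $3^{m+1}T_1^mT_0$ to a trace. There are $2j$ choices of direction and starting edge on a $j$-cycle. So the conditional mean of $X_j-X_j'$ tends in probability to $\lambda_j$ times the sum of the traces of all words of length $j$ in $T_0,T_1$ other than $T_1^j$. This limit is $\lambda_j\sum_{\alpha=0}^q(\theta_\alpha^j-b_\alpha^j)$.

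The same calculation shows that vertex-disjoint cycles contribute the product of these means to any joint factorial moment. The remaining terms are negligible. Indeed, suppose that a connected union of two or more of these cycles consists of $p$ subtrees of $H$ together with new pairs. Then it has at least $p+1$ new pairs and there are $O(n^p)$ choices for it, so the contribution is $O(1/n)$. A union which meets the cyclic part also contributes $O(1/n)$, since there are then only $O(1)$ choices for one of its pieces.

Thus, given $(H,x)$, the variables $X_j-X_j'$ are asymptotically independent Poisson variables with deterministic means. Adding the $X_j'$ and using Lemma~\ref{lem:mass} gives the result.
\end{proof}

\begin{lemma}\label{lem:primitive}
$Q(G\text{ is simple but not primitive})=o(1)$.
\end{lemma}

\begin{proof}
All cuts of $G$ have even size. We must therefore exclude a set of $s$ cells, where $3\le s\le n/2$, which spans at least $2s-2$ pairs.

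First consider small $s$. Condition on $(H,x)$ and on at most $n/2$ new pairs. Exchanging two possible partners of a remaining point changes $\prod\bK_0$ by a bounded factor. Hence any specified further pair is present with probability at most $C/n$. On $\cE_B$, the marginal of $Q$ on $H$ is at most a constant $C(B)$ times the percolation law. It follows that
\[
Q(\cE_B\cap\{F\subseteq G\})\le C(B)\,(C/n)^{|F|}\qquad\text{whenever }|F|\le n/2,
\]
where $C$ does not depend on $B$. By \eqref{eq:count}, the sets with $s\le\tau n$ contribute at most $C(B)\sum_{s=3}^{\tau n}C^s(s/n)^{s-2}$ on $\cE_B$. This is $o(1)$ for a suitable constant $\tau>0$, independent of $B$.

Now consider $s\ge\tau n$. Under $\bar\nu$, each pair in a tree of $H$ has density $\bK_1/\eps$, and $\bK_1\log\bK_1$ is integrable. The contribution of the cyclic part to the following sum is tight. So, by Markov's inequality,
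\[
\sum_{uv\in H}\log^+\big(\bK_1(x_u,x_v)/M'\big)\le\tau n/2
\]
with probability arbitrarily close to one when $M'$ and $n$ are large. The same then holds under $\bar Q$.

On this event, we may replace $\bK_1$ by $\bK_1\wedge M'$ at a cost of $e^{\tau n/2}$. Since $K\ge1/3$, there is a constant $M$ with $\bK_0+\bK_1\wedge M'\le\prod_i(K(x^i,y^i)\wedge M)$. Summing over all $H$ and applying Lemma~\ref{lem:conc}(c) bounds the contribution by $e^{-\tau n/2+o(n)}$.
\end{proof}

\section{Asymptotic analysis}\label{s:final}

For $0\le t<1$, define
\[
\Phi(t)=\exp\Big(\sum_{j\ge3}\frac{t^j}{2j}\Big)=(1-t)^{-1/2}e^{-t/2-t^2/4}.
\]

\begin{lemma}\label{lem:mk}
For every fixed $k\ge1$,
\[
\E\,Y(\cG_n)^k\longrightarrow m_k=e^{-15k/4}\prod_{\alpha>5k}\Phi(3\theta_\alpha).
\]
\end{lemma}

\begin{proof}
The product converges because $\sum_\alpha\theta_\alpha^3<\infty$. By Lemmas~\ref{lem:reduce}, \ref{lem:cycles} and~\ref{lem:primitive}, the limit of $\E Y^k$ is the mass in Lemma~\ref{lem:mass} multiplied by
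\[
\prod_{\alpha=0}^q\exp\Big(-\frac32(\theta_\alpha-b_\alpha)-\frac94(\theta_\alpha^2-b_\alpha^2)\Big).
\]
We have $\exp(\sum_{j\ge3}\lambda_j\tr T_1^j)=\prod_{\alpha\ge0}\Phi(3b_\alpha)$. All factors involving $b_\alpha$ with $\alpha\le q$ now cancel, and $b_\alpha=\theta_\alpha$ for $\alpha>q$. What remains is $e^{-15/4}$ for $\alpha=0$, a factor $e^{-3/4}$ for each $1\le\alpha\le5k$, and $\Phi(3\theta_\alpha)$ for each $\alpha>5k$. Finally, divide by the probability in \eqref{eq:prim}.
\end{proof}

\begin{lemma}\label{lem:constant}
$m_1=\sqrt2\,(5/6)^{5/2}\,e^{1/2-3\gE}A^{-6}$.
\end{lemma}

\begin{proof}
Let $y_l=6/((l+1)(l+2))$. Then $-2\log m_1$ is the limit, as $J\to\infty$, of
\[
\sum_{l=1}^{J-2}d_l\big(y_l+\tfrac12y_l^2\big)+\sum_{l=2}^{J-2}d_l\log\frac{(l-1)(l+4)}{(l+1)(l+2)}.
\]
The terms of the first sum are $2l+3+\frac3{l+1}+\frac3{l+2}$, so it equals $J^2+6\log J+6\gE-\frac{23}2+o(1)$.

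In the second sum we collect the coefficient of each $\log j$. The polynomial identity $d_{j+1}+d_{j-4}-d_{j-1}-d_{j-2}=12j$ shows that it equals
\[
12\sum_{j=1}^Jj\log j+5\log\tfrac65-\log2+\Delta_J,
\]
where
\begin{align*}
\Delta_J&=d_{J-3}\log(J+1)+d_{J-2}\log(J+2)-d_{J-1}\log(J-2)\\
&\qquad-d_J\log(J-1)-(d_{J+1}-d_{J-1})\log J\\
&=-(6J^2+6J+7)\log J+2J^2+\tfrac{21}2+o(1).
\end{align*}
By the definition of $A$,
\[
12\sum_{j=1}^Jj\log j=(6J^2+6J+1)\log J-3J^2+12\log A+o(1).
\]
Hence $-2\log m_1=12\log A+6\gE-1+5\log\frac65-\log2$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Lemmas~\ref{lem:gauge}, \ref{lem:mk} and~\ref{lem:constant} give the formula for $\E P(\cG_n)$. By \eqref{eq:prim} and Stirling's formula,
\[
\sum_G\frac1{|\Aut G|}\sim e^{-15/4}\,\frac{(4n-1)!!}{24^n\,n!}\sim\frac{e^{-15/4}}{\sqrt2\,\pi}\Big(\frac23\Big)^n(n-1)!,
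\]
where the sum is over isomorphism classes of primitive graphs. By \eqref{eq:beta}, $\beta_L$ is the product of this sum and $48n\,\E P(\cG_n)$. The result follows, since $n!\sim L!\,L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distribution}]
We apply Theorem~\ref{thm:janson} to $Y(\cG_n)$. Condition (A1) follows from Section~\ref{s:config}. For $k=1$ we have $\tr T^j=1+\zeta_j$. So Lemmas~\ref{lem:reduce}, \ref{lem:cycles} and~\ref{lem:primitive} show that, when the law of $\cG_n$ is reweighted by $Y$, the $X_j$ converge to independent Poisson variables with means $\lambda_j(1+\zeta_j)$. This is (A2). Condition (A3) holds because $\zeta_j=O(3^{-j})$.

The eigenvalues for $k=2$ are the products of two eigenvalues for $k=1$. Using the latter as notation, Lemma~\ref{lem:mk} gives
\[
\frac{m_2}{m_1^2}=\prod_{\alpha,\alpha'\ge1}\Phi(3\theta_\alpha\theta_{\alpha'})=\exp\Big(\sum_{j\ge3}\lambda_j\zeta_j^2\Big),
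\]
which is (A4). This proves convergence in distribution. Every moment of $Y(\cG_n)$ is bounded, by Lemma~\ref{lem:mk}, so the moments converge too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gamma}]
For every real $t$,
\[
\log\E W^t=\sum_{j\ge3}\lambda_j\big((1+\zeta_j)^t-1-t\zeta_j\big)<\infty .
\]
The moment generating function of a shifted gamma variable is not everywhere finite. The third cumulant of $\log W$ is $\sum_j\lambda_j\log^3(1+\zeta_j)>0$, so $\log W$ is not normal either.
\end{proof}

\appendix

\section{Technical proofs}

\subsection{Proof of Lemma~\ref{lem:gauge}}\label{s:gauge-proof}

Let $\sigma=(8\pi^2/3)\mu$ be surface measure on $\Sp$. The position-space form of the period~\cite[Section~2]{Schnetz} is as follows. Place vertices $1,2,3$ at $0$, a unit vector of $\R^4$, and $\infty$. Then $P(G)$ is the integral of $\prod|x_u-x_v|^{-2}$, over the edges not incident with vertex $3$, against $\prod_{v\ge4}d^4x_v/\pi^2$.

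Since $G$ is 4-regular, the measure
\[
dm=\prod_{uv\in G}|x_u-x_v|^{-2}\prod_vd\sigma(x_v)=\pi^{2n}\Big(\frac32\Big)^n\prod_GK\,d\mu^n
\]
is invariant under the M\"obius group $\Gamma$ of $\Sp$. This group is transitive on triples of distinct points. Stereographic projection therefore shows that, for all distinct $x_1,x_2,x_3\in\Sp$,
\begin{equation}\label{eq:three}
\int\prod_{uv\in G}|x_u-x_v|^{-2}\prod_{v\ge4}d\sigma(x_v)=\frac{\pi^{2(n-3)}P(G)}{(|x_1-x_2|\,|x_1-x_3|\,|x_2-x_3|)^4}.
\end{equation}

View $\Sp$ as the boundary of the ball model of hyperbolic space $\mathbb H^5$, with origin $o$. Normalise Haar measure on $\Gamma$ so that $g\mapsto g^{-1}o$ sends it to hyperbolic volume. For a rotation-invariant function $f\ge0$ on $\Sp^n$, put $V_f(x)=\int_\Gamma f(gx)\,dg$. As $\Gamma$ is unimodular, $\int fV_{f'}\,dm=\int f'V_f\,dm$. So $\int f\,dm$ has the same value for all $f$ with $V_f=1$.

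To find this value, let $p(x)$ be the foot of the perpendicular from $x_3$ to the geodesic $x_1x_2$. Take $f=\chi(p(x))$, where $\chi$ is a radial probability density on $\mathbb H^5$. Then $V_f=1$. Apply \eqref{eq:three}, and rotate $x_3$ to the pole of the stereographic projection, which gives a factor $8\pi^2/3$. In flat coordinates, the remaining measure is $2^{-4}|x_1-x_2|^{-4}dx_1\,dx_2$.

In the half-space model, $p(x)=(z,s)$ with $z=(x_1+x_2)/2$ and $s=|x_1-x_2|/2$. So the remaining measure projects to $(\pi^2/8)\,dz\,ds/s$, which is $(\pi^2/8)s^4$ times hyperbolic volume. Letting $\chi$ concentrate at $o=(0,1)$ gives $\int f\,dm=(\pi^4/3)\,\pi^{2(n-3)}P(G)$. That is,
\begin{equation}\label{eq:gauge}
P(G)=3\pi^2\Big(\frac32\Big)^n\int f\prod_GK\qquad\text{whenever }V_f=1 .
\end{equation}

We will take $f=w/V_w$, so it remains to estimate $V_w$. We may assume that the $x_v$ are distinct, setting $\rho=1$ otherwise. We use the conformal barycentre, as in Douady and Earle~\cite{DE}. Let $\Theta=\sum_vb_v$, where $b_v(p)=\log\big(|p-x_v|^2/(1-|p|^2)\big)$ is the Busemann function of $x_v$. In the hyperbolic metric,
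\[
|\nabla \Theta(g^{-1}o)|=\Big|\sum_vgx_v\Big|,\qquad \nabla^2\Theta=\sum_v(\mathrm{Id}-\nabla b_v\otimes\nabla b_v).
\]
The function $\Theta$ is convex and tends to infinity at the boundary, so it has a minimum $p_0$. Also $|\nabla \Theta|\ge n-2-o(1)$ on approach to the boundary, so $V_w<\infty$. Since $|\nabla \Theta(p)|\le n\dist(p,p_0)$, we have $V_w\ge cn^{-5/2}$.

Suppose that the empirical measures tend to $\mu$. Then $\Theta/n$ converges in $C^2$ on compact sets to a function with zero gradient and Hessian $\frac45\mathrm{Id}$ at $o$. Hence $p_0\to o$, and $|\nabla \Theta(p)|=(\frac45+o(1))\,n\dist(p,p_0)$ within distance $2n^{-1/3}$ of $p_0$. By convexity, $|\nabla \Theta|>n^{2/3}$ beyond this distance. Therefore
\[
V_w\sim\int_{\R^5}e^{-6n|p|^2/5}\,dp=\Big(\frac{5\pi}{6n}\Big)^{5/2}.
\]
The lemma follows from \eqref{eq:gauge}, with $\rho=(5\pi/(6n))^{5/2}/V_w$.\qed

\subsection{Proof of Lemma~\ref{lem:power}}\label{s:power-proof}

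(a) Fix the levels of all pairs, and let $F_i$ consist of the pairs of level at least $i$. Choose a forest which contains a spanning forest of every $F_i$. A pair in this forest has level $i$ with probability at most $C\,16^{-i}$, independently of the others. Hence these levels contribute at most
\[
C^s\prod_{i\ge1}\prod_X4^{e(X)}16^{-(|X|-1)}=C^s\prod_{i\ge1}\prod_X2^{4-\ell(X)}
\]
to $t(F,K)$. Here $X$ runs over the nontrivial components of $F_i$, with $|X|$ cells and $e(X)$ pairs, and $\ell(X)=4|X|-2e(X)$ is the number of points of $X$ with level below $i$.

Sparsity gives $\ell(X)\ge6$, so $2^{4-\ell(X)}\le2^{-\ell(X)/3}$. Each cell $v$ contributes to $\sum_X\ell(X)$ for $\osc(v)$ values of $i$. The integral in (a) is therefore at most $C^s\sum2^{-\Osc/12}$, summed over all assignments of levels.

Every component of $F$ has a free point. We can thus order the cells so that each has a free point or is adjacent to an earlier cell. When we reach a cell, one of its levels is known, and summing over the other three costs at most $\sum_{j\ge0}(2j+1)^32^{-j/12}$. This proves (a).

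(b) We argue in the same way. Now $\ell(X)<6$ is possible only when $|X|\ge n-1$. Such a component has diameter at most $2^{1-i}n$, so $2^i=O(n)$ on the support of $w$. Each of these values of $i$ costs an extra factor of at most $16$, giving $O(n^4)$ in total. For the same reason, some pair has level $O(\log n)$. We begin the summation from such a pair, at a further cost of $O(n\log n)$.\qed

\subsection{Proof of Lemma~\ref{lem:conc}}\label{s:conc-proof}

In this section $k$ is fixed, and $\|\cdot\|$ is the norm of $L^{4/3}(\mu)$. We use two published results for the case $k=1$. Lieb's sharp Hardy--Littlewood--Sobolev inequality~\cite{Lieb} states that
\begin{equation}\label{eq:HLS}
\langle f,Tf'\rangle\le\|f\|\,\|f'\| .
\end{equation}
Lieb's description of the optimisers and the compactness theorem of Lions~\cite[Theorem~2.1]{Lions} together give the following. If $f_m\ge0$, $\|f_m\|=1$ and $\langle f_m,Tf_m\rangle\to1$, then there are M\"obius maps $g_m$, with conformal factors $|g_m'|$, such that $\|f_m-|g_m'|^3\|\to0$. Applying \eqref{eq:HLS} to one coordinate at a time extends it to every $k$.

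\begin{lemma}\label{lem:stable}
Let $f_m\ge0$ be functions on $\Omega$ with $\|f_m\|=1$ and $\langle f_m,Tf_m\rangle\to1$. If $\int x^if_m(x)^{4/3}\to0$ for $i=1,\dots,k$, then $\|f_m-1\|\to0$.
\end{lemma}

\begin{proof}
Suppose first that $k=1$. The barycentre of $|g'|^4\mu$ vanishes only when $g^{-1}o=o$, and approaches the sphere when $g^{-1}o$ does. Hence $g_m^{-1}o\to o$ and $|g_m'|\to1$ uniformly, as required.

For $k\ge2$, drop the index $m$ and single out one coordinate $x\in\Sp$. Write $f(x,\cdot)=F(x)u_x$, where $F,u_x\ge0$ and $\|u_x\|=1$. Let $T'$ be the operator on the other coordinates. Then
\[
\langle f,Tf\rangle=\iint K(x,y)F(x)F(y)\langle u_x,T'u_y\rangle .
\]
By \eqref{eq:HLS} and the case $k=1$, we have $\|F-1\|\to0$. Since $K\ge1/3$, it follows that $\langle u_x,T'u_y\rangle\to1$ in measure.

As $T'u_y$ has $L^4$ norm at most one, we obtain $\|u_x+u_{x'}\|\to2$ in measure. Uniform convexity then gives $\|u_x-u_{x'}\|\to0$ in measure. So averaging $f$ over the chosen coordinate changes it by $o(1)$ in norm. This holds for each coordinate, and averaging is a contraction, so $\|f-\int f\|\to0$.
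\end{proof}

Next we treat the bounded kernels $\bK^M(x,y)=\prod_i(K(x^i,y^i)\wedge M)$. Let $\cB(\delta,c)$ be the event that $\dist(\omega(G,x),\omega_*)\ge\delta$ and $|\sum_vx_v^i|\le cn$ for all $i$.

\begin{lemma}\label{lem:bounded}
For fixed $M\ge1$ we have $\E\,t(G,K\wedge M)^k\le e^{o(n)}$. For each $\delta>0$ there is $c>0$, independent of $M$, such that
\[
\E\int\one_{\cB(\delta,c)}\prod_G\bK^M\le e^{-cn}
\]
for every fixed $M$ and all large $n$.
\end{lemma}

\begin{proof}
Given $\vartheta>0$, partition $\Omega$ into finitely many pieces of positive measure and diameter at most $\vartheta$. Let $J$ be the infimum of $\bK^M$ on each product of two pieces. We may choose the partition so that $\bK^M\le e^\vartheta J$.

Classify $(G,x)$ by the mass which $\omega(G,x)$ gives to each product. There are $n^{O(1)}$ classes. Represent a class by a symmetric probability density $p$ on $\Omega^2$, constant on the products, and write its marginal density as $f^{4/3}$.

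By Stirling's formula, and up to polynomial factors, the positions have this marginal with probability $\exp(-n\int f^{4/3}\log f^{4/3})$. The pairing then has class $p$ with probability $\exp\big(-2n\int p\log(p/(f\otimes f)^{4/3})\big)$. So the class contributes at most
\[
n^{O(1)}e^{2\vartheta n-2n\Xi},\qquad\text{where}\quad\Xi=\int p\log\frac p{(f\otimes f)J}.
\]
Let $z=\int(f\otimes f)J$. Then $z\le\langle f,Tf\rangle\le1$, and Pinsker's inequality gives
\[
\Xi\ge-\log z+\tfrac12\big\|p-(f\otimes f)J/z\big\|_1^2\ge0 .
\]
Letting $\vartheta\to0$ proves the first claim.

For the second, take $\vartheta\le c/4$. Suppose that a class meets $\cB(\delta,c)$ and has $\Xi\le c$. Then $z\ge e^{-c}$, and the barycentres of $f^{4/3}$ have length at most $2c$. By Lemma~\ref{lem:stable}, $\|f-1\|$ is small when $c$ is small, uniformly in $M$. Also
\[
\|(f\otimes f)J-\bK\|_1\le(1-z)+2\|f-1\|,
\]
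by \eqref{eq:HLS}. Hence $p$ is close to $\bK$ in $L^1$, which contradicts $\dist(\omega(G,x),\omega_*)\ge\delta$ if $c$ is small enough. So $\Xi>c$ for every class which meets $\cB(\delta,c)$.
\end{proof}

Define
\[
\Lambda=\max\Big\{1,\ \limsup_{n\to\infty}(\E I^k)^{1/n}\Big\},
\]
which is finite by Lemma~\ref{lem:power}(b). We will show that $\Lambda=1$. Below, $\psi(\gamma)$ denotes a quantity which tends to zero with $\gamma$. It may depend on $k$ and $\Lambda$, but not on $M$, and may change from line to line.

Put $U(F)=t(F,K)$ if $F$ is sparse, and $U(F)=t(F,K\wedge M)$ otherwise. Let $\Pi(G)$ be the set of ordered partitions $(V_0,V_1,V_2)$ of the cells, with empty parts allowed, such that each part has at most $(1-\tau)n$ cells and at most $\gamma n$ pairs join different parts.

\begin{lemma}\label{lem:cuts}
For fixed $M\ge1$ and $\tau,\gamma\in(0,1/2]$,
\[
\E\sum_{\Pi(G)}\prod_{i=0}^2U(G[V_i])^k\le\Lambda^n\,e^{(\psi(\gamma)-\tau)n+o(n)}.
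\]
\end{lemma}

\begin{proof}
We claim that, for $m\le n$ and $\ell\le\gamma n$,
\begin{equation}\label{eq:open}
\sum_FU(F)^k\le(4m-1)!!\;n^{-\ell/2}\,\Lambda^m\,e^{\psi(\gamma)n+o(n)},
\end{equation}
where $F$ runs over the subpairings on $m$ given cells with $\ell$ free points. We will use the bound $\ell^\ell\ge n^\ell e^{-\psi(\gamma)n}$.

Each $F$ can be completed to a pairing in $(\ell-1)!!$ ways, and each pairing arises from $\binom{2m}{\ell/2}$ choices of $F$. Adding a pair multiplies $t(F,K\wedge M)$ by at least $1/3$. So the first part of Lemma~\ref{lem:bounded} gives the required bound for the terms which are not sparse.

For the sparse terms we may assume that $\ell$ exceeds a large constant. Indeed, adding a bounded number of isolated cells changes \eqref{eq:open} only by a polynomial factor. Now add $\ell$ new cells. Match their first points with the free points of $F$, and pair their other points to form a robust cubic graph. This can be done in at least $c\,\ell!\,(3\ell-1)!!$ ways.

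The resulting pairing $G'$ is simple, and we check that it is primitive. Take a set $X$ with at least two cells in it and at least two outside it. By taking complements, we may assume that it contains $j\le\ell/2$ new cells.
\begin{itemize}
\item If $j=0$ then at least six edges leave $X$, because $F$ is sparse.
\item If $j\ge3$ then at least five edges leave $X$, and hence at least six by parity.
\item If $j\in\{1,2\}$ then at least $2j+2$ edges leave the set of new cells in $X$. This suffices if $X$ has no old cells. Otherwise, at least four edges leave its set of old cells, and at most $j$ edges join the two sets. So at least $4+(2j+2)-2j=6$ edges leave $X$.
\end{itemize}

Apply \eqref{eq:three} to $G'$ with three new cells in fixed positions. Bounding $K$ below by $1/3$ on the $5\ell/2$ added pairs gives
\[
I(G')\ge cY(G')\ge n^{-O(1)}\,3^{-5\ell/2}\,t(F,K).
\]
The pairings $G'$ are all distinct. By the definition of $\Lambda$,
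\[
\ell!\,(3\ell-1)!!\sum_{F\text{ sparse}}t(F,K)^k\le3^{5k\ell/2}\,(4m+4\ell-1)!!\;\Lambda^{m+\ell}e^{o(n)}.
\]
This proves \eqref{eq:open}, since $(4m+4\ell-1)!!\le(4m-1)!!\,(8n)^{2\ell}$.

Now fix the sizes $m_i$ of the parts and the numbers $\ell_i$ of free points in $G[V_i]$. There are $n^{O(1)}$ choices. The free points can be paired in at most $n^{(\ell_0+\ell_1+\ell_2)/2}$ ways, which cancels the powers of $n$ in \eqref{eq:open}. Finally, by Stirling's formula,
\[
\binom n{m_0,m_1,m_2}\frac{\prod_i(4m_i-1)!!}{(4n-1)!!}\le n^{O(1)}\prod_i\Big(\frac{m_i}n\Big)^{m_i}\le n^{O(1)}e^{-\tau n}.\qedhere
\]
\end{proof}

The last ingredient separates the very short edges of a configuration from the others.

\begin{lemma}\label{lem:split}
For all $B,\gamma>0$ there is $M\ge1$ with the following property. Let $G$ be primitive, and let $x\in\Sp^n$ satisfy $w(x)>0$ and $\Osc\le Bn$. Then the cells have a partition $(V_0,V_1,V_2)$ such that
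\begin{itemize}
\item[\emph{(i)}] the sum of $\lev(e)+1$ over the pairs $e$ joining different parts is at most $\gamma n$;
\item[\emph{(ii)}] $K\le M$ on every pair inside $V_0$;
\item[\emph{(iii)}] $|V_1|,|V_2|\le24n/25$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $t_0$ so that $40(i+1)2^{-i}\le\gamma/2$ for all $i>t_0$. Then choose $t_1$ so that $\sum_{t=t_0}^{t_1}1/(t+1)>8B/\gamma$, and put $M=4^{t_1+1}$.

Let $N_t$ count the pairs of level at most $t$ which meet a cell having a point of level above $t$. Then $\sum_tN_t\le4\Osc\le4Bn$, so some $t\in[t_0,t_1]$ has $(t+1)N_t\le\gamma n/2$. Let $V_0$ consist of the cells whose points all have level at most $t$. This gives (ii).

Some coordinate $z_v$ of $x_v$ satisfies $\sum_v|z_v|\ge\sum_vz_v^2\ge n/5$. Since $\sum_vz_v=o(n)$, at least $n/25$ cells have $z_v>1/20$, and at least $n/25$ have $z_v<-1/20$. Choose $s$ uniformly from $[-1/20,1/20]$, and divide the cells outside $V_0$ into $V_1$ and $V_2$ according to the sign of $z_v-s$. This gives (iii).

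Pairs of level at most $t$ which join different parts are counted by $N_t$, so they contribute at most $\gamma n/2$ in (i). A pair of level $i>t$ avoids $V_0$, and joins $V_1$ to $V_2$ with probability at most $20\cdot2^{-i}$. The expected contribution of these pairs is at most $\gamma n/2$, so (i) holds for some $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
By Lemma~\ref{lem:power}(b), we can fix $B$ so that the configurations with $\Osc>Bn$ contribute at most $e^{-n}$ to $I(G)$, for every primitive $G$. Let $0<\tau<1/25$. Take $\gamma$ sufficiently small in terms of $\tau$, and take $M$ from Lemma~\ref{lem:split}.

Call $x\in\Sp^n$ \emph{tame} if there is a partition satisfying (i)--(iii) with $|V_0|\ge(1-\tau)n$, and \emph{wild} otherwise. Write $I=I_{\rm tame}+I_{\rm wild}$ accordingly.

A connected $G$ has at most $e^{\psi(\gamma)n}$ partitions with at most $\gamma n$ pairs between the parts. To see this, choose these pairs, and then assign each of the at most $\gamma n+1$ remaining components to a part. Under (i), the product of $K$ over the pairs between parts is at most $4^{\gamma n}$. Under (iii), $G[V_1]$ and $G[V_2]$ are sparse.

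For a wild $x$ with $w(x)>0$ and $\Osc\le Bn$, the partition from Lemma~\ref{lem:split} belongs to $\Pi(G)$. Therefore, for primitive $G$,
\[
I_{\rm wild}\le e^{-n}+4^{\gamma n}\sum_{\Pi(G)}\prod_{i=0}^2U(G[V_i]).
\]
By H\"older's inequality, the bound on the number of partitions, and Lemma~\ref{lem:cuts},
\begin{equation}\label{eq:wild}
\E I_{\rm wild}^k\le\Lambda^n\,e^{-\tau n/2+o(n)}.
\end{equation}

For tame $x$, sum over the partitions, and bound the pairs between parts as before. Integrating over the positions in $V_1\cup V_2$ costs at most $C^{\tau n}$, by Lemma~\ref{lem:power}(a). Now give these cells new independent uniform positions, and restore the at most $4\tau n$ pairs which meet them, using the kernel $K\wedge M$. This costs at most $3^{4\tau n}$. Hence
\begin{equation}\label{eq:tame}
I_{\rm tame}\le e^{C\tau n}\,t(G,K\wedge M),
\end{equation}
where $C$ does not depend on $\tau$ or $M$.

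By \eqref{eq:wild}, \eqref{eq:tame} and Lemma~\ref{lem:bounded},
\[
\E I^k\le e^{Ck\tau n+o(n)}+\Lambda^n\,e^{-\tau n/2+o(n)}.
\]
This forces $\Lambda\le e^{Ck\tau}$. As $\tau$ is arbitrary, $\Lambda=1$, which proves (a).

For (b), let $c$ be the constant given by Lemma~\ref{lem:bounded} for $\delta/2$. The configurations in $\Omega^n$ with at least one wild coordinate contribute at most $k\,\E(I_{\rm wild}I^{k-1})$. This is exponentially small, by H\"older's inequality, \eqref{eq:wild} and (a).

If all $k$ coordinates are tame, apply the argument for \eqref{eq:tame} to each of them. At most $k\tau n$ cells receive new positions. This changes the edge measure and the barycentres by $O(\tau)$, whatever the new positions are. So, for small $\tau$, a configuration with $\bw>0$ and $\dist(\omega(G,x),\omega_*)\ge\delta$ is always replaced by one in $\cB(\delta/2,c)$. The total contribution is therefore at most $e^{Ck\tau n-cn}$. Since $c$ does not depend on $M$, we can choose $\tau<c/(2Ck)$, and (b) follows.

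Finally, suppose that $(V_0,V_1)$ is a cut as in (c). Then
\[
t(G,K\wedge M)\le M^4\,U(G[V_0])\,U(G[V_1]).
\]
Apply Lemma~\ref{lem:cuts} with $V_2=\emptyset$ and $\Lambda=1$, and let $\gamma\to0$. This proves (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Balduf} P.-H. Balduf, Statistics of Feynman amplitudes in $\phi^4$-theory, \emph{J. High Energy Phys.} 11 (2023), 160.

\bibitem{BS} P.-H. Balduf and K. Shaban, Predicting Feynman periods in $\phi^4$-theory, \emph{J. High Energy Phys.} 11 (2024), 038.

\bibitem{Bollobas} B. Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, \emph{European J. Combin.} 1 (1980), 311--316.

\bibitem{BF} M. Borinsky and A. Favorito, Feynman integrals at large loop order and the log-$\Gamma$ distribution, arXiv preprint, 2025.

\bibitem{dCR} C. de Calan and V. Rivasseau, Local existence of the Borel transform in Euclidean $\Phi^4_4$, \emph{Comm. Math. Phys.} 82 (1981), 69--100.

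\bibitem{DE} A. Douady and C. J. Earle, Conformally natural extension of homeomorphisms of the circle, \emph{Acta Math.} 157 (1986), 23--48.

\bibitem{FMRS} J. Feldman, J. Magnen, V. Rivasseau and R. S\'en\'eor, Bounds on completely convergent Euclidean Feynman graphs, \emph{Comm. Math. Phys.} 98 (1985), 273--288.

\bibitem{GSV} A. Galanis, D. \v Stefankovi\v c and E. Vigoda, Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region, \emph{J. ACM} 62 (2015), Article 50.

\bibitem{GIL} C. Greenhill, M. Isaev and G. Liang, Spanning trees in random regular uniform hypergraphs, \emph{Combin. Probab. Comput.} 31 (2022), 29--53.

\bibitem{GKW} C. Greenhill, M. Kwan and D. Wind, On the number of spanning trees in random regular graphs, \emph{Electron. J. Combin.} 21(1) (2014), P1.45.

\bibitem{Janson} S. Janson, Random regular graphs: asymptotic distributions and contiguity, \emph{Combin. Probab. Comput.} 4 (1995), 369--405.

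\bibitem{KP} M. V. Kompaniets and E. Panzer, Minimally subtracted six-loop renormalization of $O(n)$-symmetric $\phi^4$ theory and critical exponents, \emph{Phys. Rev. D} 96 (2017), 036016.

\bibitem{Lieb} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, \emph{Ann. of Math.} 118 (1983), 349--374.

\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, part 2, \emph{Rev. Mat. Iberoamericana} 1(2) (1985), 45--121.

\bibitem{Lipatov} L. N. Lipatov, Divergence of the perturbation-theory series and the quasi-classical theory, \emph{Sov. Phys. JETP} 45 (1977), 216--223.

\bibitem{MNRS} J. Magnen, F. Nicol\`o, V. Rivasseau and R. S\'en\'eor, A Lipatov bound for $\phi^4_4$ Euclidean field theory, \emph{Comm. Math. Phys.} 108 (1987), 257--289.

\bibitem{MWB} A. J. McKane, D. J. Wallace and O. F. de Alcantara Bonfim, Non-perturbative renormalisation using dimensional regularisation: applications to the $\epsilon$ expansion, \emph{J. Phys. A} 17 (1984), 1861--1876.

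\bibitem{RW} R. W. Robinson and N. C. Wormald, Almost all cubic graphs are Hamiltonian, \emph{Random Structures Algorithms} 3 (1992), 117--125.

\bibitem{Schnetz} O. Schnetz, Quantum periods: a census of $\phi^4$-transcendentals, \emph{Commun. Number Theory Phys.} 4 (2010), 1--47.

\bibitem{Wormald} N. C. Wormald, The asymptotic connectivity of labelled regular graphs, \emph{J. Combin. Theory Ser. B} 31 (1981), 156--167.

\end{thebibliography}

\end{document}
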